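# The scaling limit of Riemannian first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random Riemannian metric on the plane, built from Poisson noise by a local, monotone and isotropic rule, converges to the directed landscape. In particular, its distances have GUE Tracy–Widom fluctuations, its exponents are $1/3$ and $2/3$, and its geodesics converge to the directed geodesic. The model is undirected, has no known exact formulas, and contains no small parameter. The result follows from a characterization of the directed landscape by symmetry, independence, positive association and regularity, which assumes neither the value of an exponent nor a stationary measure.

## 1 Introduction

### 1.1 Random metrics in the plane

Place a smooth bump at each point of a Poisson process, and measure lengths in the resulting conformal metric. From far away this looks like a multiple of the Euclidean metric. What does the error look like?

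The predicted answer is the **directed landscape** $\mathcal L$, constructed in [DOV]. Dauvergne and Virág [DV] showed that $\mathcal L$ is the limit of the classical solvable last passage models, and put forward the expectation that the same holds for most planar metrics made from independent noise. We prove this for a natural family of true metrics.

### 1.2 New results

- Riemannian first passage percolation converges to the directed landscape, together with its geodesics.
- The directed landscape is the only random plane geometry with a short list of soft properties. The $1:2:3$ scaling is a consequence of these properties.
- The main step shows that the soft properties force Brownian motion to be stationary. We derive a heat equation by cutting a growth profile at a competition interface and inserting a small gap.

### 1.3 The main theorems

Let $\Pi$ be a rate-one Poisson process on $\mathbb R^2$. Let $\varphi\ge0$ be smooth, radial, compactly supported and not identically zero. Let $\psi:\mathbb R\to(0,\infty)$ be smooth, strictly increasing, and bounded away from $0$ and $\infty$. Define
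$$d(p,q)=\inf_{\gamma:p\to q}\int_\gamma\psi\Big(\sum_{z\in\Pi}\varphi(\gamma-z)\Big)\,|d\gamma| .$$
Write $d_n=d((0,0),(0,n))$ and $\mu=\lim \mathbb E d_n/n$. Let $\mathrm{TW}$ have the GUE Tracy–Widom law, and set
$$Q_n=\operatorname{SD}(d_n)/\operatorname{SD}(\mathrm{TW}),\qquad W_n=\sqrt{2nQ_n/\mu}.$$
On $\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\}$ define
$$\mathcal M_n(x,s;y,t)=\frac{\mu n(t-s)-d\big((W_nx,ns),(W_ny,nt)\big)}{Q_n}.$$

**Theorem 1.1.** *As $n\to\infty$, $\mathcal M_n\to\mathcal L$ in law, uniformly on compact subsets of $\mathbb R^4_\uparrow$. In particular, $(\mu n-d_n)/Q_n\to\mathrm{TW}$ in law and with all moments. Moreover, $Q_{an}/Q_n\to a^{1/3}$ for every $a>0$, so $Q_n=n^{1/3+o(1)}$ and $W_n=n^{2/3+o(1)}$.*

**Theorem 1.2.** *Fix $(x,s;y,t)\in\mathbb R^4_\uparrow$, and let $\gamma_n$ be a $d$-geodesic from $(W_nx,ns)$ to $(W_ny,nt)$. Jointly with the convergence above, the image of $\gamma_n$ under $(u,v)\mapsto(u/W_n,v/n)$ converges in law, in the Hausdorff topology, to the $\mathcal L$-geodesic from $(x,s)$ to $(y,t)$.*

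The proof uses the model only to check that its subsequential limits form an **admissible family**, see Definition 2.2. Roughly, this is a compact, scale-invariant set of laws with the symmetries, independence and regularity expected of a limit of isotropic first passage percolation.

**Theorem 1.3.** *Every member of an admissible family is the law of $a^2\mathcal L(x/a,s;y/a,t)$ for some $a>0$.*

**Remark 1.4 (What remains open).** We normalize by the standard deviation, and we do not show that $Q_n/n^{1/3}$ converges. Lattice models are not covered, since we use rotation invariance to get shear invariance in the limit.

### 1.4 Outline of the proof

The proof has three steps.

1. *Subsequential limits.* The concentration estimates of Basu, Sidoravicius and Sly [BSS1] give tightness. All later work takes place in a limit $\mathcal M$, where geodesics do not backtrack.
2. *Brownian motion is stationary.* Color the left part of an initial condition red and the right part blue, and move the blue part right by a small amount $m$. The expected optimal value goes up. The gain is a sum of nonnegative terms, each from a place where a nearly optimal path touches the color interface. Ties between red and blue are resolved at such places too. A coupling across scales shows that the neighborhood of such a place forgets the initial condition. So the gain is a constant times the density of ties, which is a heat equation.
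3. *Identification.* Switching between two nearby times of the stationary process has a universal law. This lets us replace $\mathcal M$ by $\mathcal L$ one time step at a time. Hence $\mathcal M$ has KPZ fixed point marginals, and a theorem of Dauvergne and Zhang [DZ] finishes the proof.

### 1.5 More related work

For rotationally invariant models, [BSS1] proved concentration at the scale of the standard deviation and the KPZ scaling relation, without finding the exponents. Variance bounds of order $n^{1-\epsilon}$ are proved in [BSS2, AB]. For general directed weights, Tracy–Widom and directed landscape limits are known in thin rectangles [BS, BM, MZ].

Several of our tools have antecedents. The chaining in Section 2 follows [DV, BSS1], and the bound on disjoint geodesics follows [BHS]. For competition interfaces, see [FP]. Our coupling is in the spirit of the ratio limit theorems of critical percolation [K, GPS], and the use of many regular scales to force geodesics through a prescribed structure follows [GM]. Gu and Quastel [GQ] proved Brownian invariance for the KPZ equation by Stein's method. Quastel and Sarkar [QS] compared two growth processes with a common invariant measure. The law in Lemma 7.1 is a form of the identity in [R, EJS].

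### 1.6 A short guide to the paper

Sections 2 and 3 are preparatory. Section 4 proves matching bounds on the probability that a tie is resolved in a given time interval. Section 5 is the heart of the paper. Sections 6 and 7 deduce Brownian invariance and identify the limit. Positive constants $c,C$ may change from line to line.

## 2 Preliminaries: subsequential limits

### 2.1 Admissible families

We say that a family of random variables has **good tails** if $\mathbb P(|X|>x)\le Ce^{-x^\theta}$ for common $C,\theta>0$. Our input on the model is the following.

**Theorem 2.1** ([BSS1]). *The variables $(d_n-\mu n)/Q_n$, $n\ge1$, have good tails, and $\mathbb Ed_n-\mu n\ge cQ_n$. For some $\alpha>0$ and all $a,n\ge1$,*
$$ca^\alpha\le Q_{an}/Q_n\le Ca^{3/4}.$$

In [BSS1] the growth bounds are given for an auxiliary scale, which is shown there to be comparable to the standard deviation.

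For a continuous $\mathcal M:\mathbb R^4_\uparrow\to\mathbb R$, put
$$\mathcal E(x,s;y,t)=\mathcal M(x,s;y,t)+\frac{(y-x)^2}{t-s}.$$
A **path** is a continuous function $\pi:[s,t]\to\mathbb R$. Its length $|\pi|$ is the infimum over partitions of $\sum\mathcal M(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$. It is a **geodesic** if $|\pi|=\mathcal M(\pi(s),s;\pi(t),t)$. A **slab** is the restriction of $\mathcal M$ to a time interval.

For closed $U\subset\mathbb R$, let $\mathcal F_U$ be generated by the variables
$$\sup\{|\pi|:\ \pi:[s,t]\to U_0,\ \pi(s)\in U_1,\ \pi(t)\in U_2\},\tag{2.1}$$
where $U_0,U_1,U_2\subset U$ are compact intervals. A **ceiling event** for $U$ is a countable intersection of events, each saying that a finite sum of such variables is at most a constant. Fix a large $b$ and let $\lambda(x)=\log^b(e+|x|)$.

**Definition 2.2.** A compact set $\mathfrak M$ of laws of continuous functions on $\mathbb R^4_\uparrow$ is **admissible** if the following hold, with bounds uniform over $\mathfrak M$.

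- **(A1)** $\mathcal M(x,r;y,t)=\max_z[\mathcal M(x,r;z,s)+\mathcal M(z,s;y,t)]$ for $r<s<t$. Slabs with disjoint interiors are independent.
- **(A2)** The law of $\mathcal E$ is invariant under translations, shears $(x,t)\mapsto(x+\theta t,t)$, and time reversal.
- **(A3)** There are $q_i>0$, $i\in\mathbb Z$, with $q_0=1$ and $c2^{\alpha k}\le q_{i-k}/q_i\le C2^{3k/4}$ for $k\ge0$. With $r_i=2^{-i}$ and $w_i=\sqrt{r_iq_i}$, the law of $q_i^{-1}\mathcal M(w_ix,r_is;w_iy,r_it)$ is in $\mathfrak M$.
- **(A4)** $\mathbb E\mathcal M(0,0;0,1)\le-c$. For intervals $S$ with $|S|\le2^{10}r_i$, the following variables have good tails:
$$\xi_i(z,S)=\sup_{s<t\in S,\ x,y}\frac{|\mathcal E(x,s;y,t)|}{q_i\,\lambda\big((|x-z|+|y-z|)/w_i\big)} .$$
- **(A5)** The fields $\mathcal F_U$ of sets at positive distance from each other are independent. Let $U,U'$ be at positive distance, with $U=\emptyset$ allowed. If $\Psi\ge0$ is $\mathcal F_U$-measurable, and $E_1,E_2$ are ceiling events for $\mathbb R$ and $U'$ respectively, then
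$$\mathbb E[\Psi;E_1\cap E_2]\ge\mathbb E[\Psi;E_1]\,\mathbb P(E_2).$$
- **(A6)** For each $A$, the maximal number of disjoint geodesics $[0,1]\to[-A,A]$ is tight.

We call $i$ a **level**. Working **in the units of level $i$** means applying the rescaling in (A3).

**Proposition 2.3.** *The functions $\mathcal M_n$ are tight, and their limit laws form an admissible family. Rescaled $d$-geodesics are jointly tight, and their limits are graphs of geodesics.*

*Proof.* We may assume $\mu=1$.

**Step 1: A uniform bound.** Let $n_k=2^{-k}n$ and $A\ge2$. We claim there is a variable $\Xi$, with good tails uniformly in $n,A$, such that
$$\big|d(p,q)-|p-q|\big|\le\Xi\,(k+\log A)^bQ_{n_k}\tag{2.2}$$
whenever $p,q\in[-AW_n,AW_n]\times[-An,An]$, $k\ge 0$ and $\max(1,|p-q|)\le n_k$.

Let $\mathcal N_l$ be the grid of mesh $A^{-1}4^{-l-2}$ in rescaled coordinates, in a constant multiple of this box. It has at most $(A2^l)^C$ points. By Theorem 2.1, isotropy and a union bound, (2.2) holds with $k=l$ for all $l$ and all pairs in $\mathcal N_l\cup\mathcal N_{l+1}$ at distance $O(n_l)$.

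Now let $|p-q|\asymp n_k$. Mark the points of the segment $pq$ at distance $n_l$, $l>k$, from either end, and move each to $\mathcal N_l$. The displacement normal to the segment is $O(W_{n_l})$, so it adds $O(Q_{n_l})$ to the Euclidean length. Stop when $n_l\asymp1$ and sum over $l$. This gives the upper bound on $d(p,q)$. For the lower bound, extend the segment by $n_k$ at both ends to grid points $p',q'$, and use $d(p,q)\ge d(p',q')-d(p',p)-d(q,q')$.

**Step 2: Tightness.** By (2.2), geodesics between points of a bounded rescaled set stay in a bounded rescaled set. Also, halving a piece of a geodesic whose chord has length of order $n_k$ turns the chord by at most $C(1+\Xi)k^bW_{n_k}/n_k$. These bounds grow geometrically in $k$, so the same expression bounds the angle between such a chord and the time axis. Hence limits of geodesics are graphs of paths.

Rerouting the first or last piece shows that moving an endpoint by at most $(W_{n_k},n_k/2)$ changes $\mathcal M_n$ by at most $C(1+\Xi)^2k^{2b}2^{-\alpha k}$. This gives tightness, the composition law and the claim on geodesics.

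**Step 3: Properties (A1)–(A5).** The set of limits is compact and closed under rescaling, with $q_i=\lim Q_{r_in}/Q_n$. Rotation by the angle $\theta W_n/n$ becomes a shear. Together with (2.2) and Theorem 2.1, this gives (A2)–(A4). Slabs are independent since geodesics do not backtrack in the limit and $d$ has finite range of dependence.

The variable (2.1) is the decreasing limit of versions in which the path is constrained only on a time grid of mesh $2^{-k}(t-s)$. These versions are continuous functions of $\mathcal M$. Consider their analogues for $\mathcal M_n$. With probability tending to one as $n\to\infty$ and then $k\to\infty$, they agree with decreasing functions of the Poisson points in a fixed small neighborhood of the strip over $U$.

This gives the independence in (A5). For the inequality, condition on the Poisson points near $U$ and apply the Harris inequality to the others. This passes to the limit for continuous monotone functions of finitely many variables (2.1), and then extends to $\Psi,E_1,E_2$ by approximation.

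**Step 4: Property (A6).** Rescale so that the time interval is $[0,N]$, with $N$ a large power of two. By (A3) and (A4), with high probability all the geodesics in question have length at least $-N^{7/8}$.

A corridor is a choice of a window of small fixed width at each integer time. By (A2) and (A4), the best length between two consecutive windows is at most a variable with mean below $-c/2$ and good tails. So for large $N$, a given corridor contains a path of length above $-2N^{7/8}$ with probability less than $1/2$.

Disjoint paths are at positive distance, so in the prelimit they are certified by disjoint sets of unit cells. By the van den Berg–Kesten–Reimer inequality [AGH], a corridor contains $k$ disjoint paths of length at least $-N^{7/8}$ with probability at most $2^{-k}$. Only $C(A,N)$ corridors are needed. ∎

From now on $\mathcal M$ belongs to an admissible family. By (A1) and (A4), leftmost geodesics exist, and they are ordered like their endpoints.

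### 2.2 Straightness

The error in (A4) grows logarithmically, while a displacement has quadratic cost. We often use this without comment to confine paths. For example, if an interval $S$ of bounded length is cut into pieces $S_l$, then
$$\sum_l\xi_0(z,S_l)\le K\quad\Longrightarrow\quad\xi_0(z,S)\le CK\lambda(K).\tag{2.3}$$

**Lemma 2.4.** *Let $i_0\le j$, $K\ge1$ and $K_i=K2^{(j-i)/16}$. Let $\pi$ be a path on $[t,t+r_{i_0}]$ whose length is within $Kq_j$ of that of a geodesic with the same endpoints, and suppose $|\pi(t)-z|\le w_j$. Set $a_i=|\pi(t+r_i)-\pi(t)|/w_i$. If $a_{i_0}\le K_{i_0}$ and $\xi_i(z,[t,t+r_i])\le K_i$ for $i_0\le i\le j$, then $a_i\le CK_i$ for these $i$.*

*Proof.* Let $v_i$ be the average velocity of $\pi$ on $[t,t+r_i]$, and let $D=\max a_i/K_i$. Comparing with the geodesic over this interval gives
$$r_i(v_{i+1}-v_i)^2\le CK_iq_i\lambda(a_i+a_{i+1}).$$
So $|v_{i+1}-v_i|\le C\sqrt{\lambda(D)}\,K_iw_i/r_i$. By (A3), $K_iw_i/r_i$ grows geometrically in $i$. Summing gives $D\le C\sqrt{\lambda(D)}$, so $D\le C$. ∎

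Let $g_t(x)=\max_y\mathcal M(x,t;y,T)$, with $T-t\ge r_j$. Applying the lemma and rerouting the first piece of a geodesic gives
$$\sup_{|x-z|\le w_j}|g_t(x)-g_t(z)|\le CK^2q_j,\qquad K=1+\max_{i\le j,\ r_i\le T-t}2^{-(j-i)/16}\xi_i(z,[t,t+2r_i]).\tag{2.4}$$
This $K$ has good tails. The same bound holds for $g_t(x)=\mathcal M(x,t;y,T)$ when $T-t\asymp1$ and $|y-z|$ is bounded.

## 3 Spikes and gates

This section builds events of positive probability that force geodesics through chosen places. All constants are uniform over $\mathfrak M$.

**Lemma 3.1.**

1. *There is $\delta\in(0,10^{-4})$ such that for $t\in[1/4,1]$, the leftmost geodesics from $(-\delta,0)$ to $(-\delta,t)$ and from $(\delta,0)$ to $(\delta,t)$ meet with probability at least $0.9$.*
2. *The number of values $\pi(1)$, over leftmost geodesics $\pi$ on $[0,2]$ with endpoints in a fixed bounded set, is tight.*

*Proof.* For 1, consider the ordered geodesics from $(2i\delta,0)$ to $(2i\delta,t)$, $0\le i\le1/\delta$. By (A6), the number of consecutive pairs that are disjoint is tight. Now use translation invariance.

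For 2, two leftmost geodesics with different values at time $1$ are disjoint on $[0,1]$ or on $[1,2]$. Apply (A6) and Ramsey's theorem. ∎

We fix this $\delta$. On the event in part 1, all leftmost geodesics between the two windows $[-\delta,\delta]$ pass through the first meeting point. We call it the **gate point**.

**Lemma 3.2.** *We have $\mathbb P(\mathcal M(0,0;0,1)\ge c)\ge c$.*

*Proof.* By compactness, it is enough to rule out that $\mathcal M(0,0;0,1)\le0$ almost surely. In that case $\mathcal E\le0$ over integer durations.

By (A4) and continuity, there are $\epsilon,p>0$ such that with probability at least $p$ we have $\mathcal M(x,0;y,1)<-\epsilon$ for all $|x|,|y|\le2\epsilon$. A path on $[0,k]$ with length above $-\epsilon^2/k$ stays within $\epsilon$ of its start at integer times. So such a path starts in a given unit interval with probability at most $C\epsilon^{-1}(1-p)^k$.

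Fix $k$ large. With high probability, the geodesic from $(0,0)$ to $(0,Nk)$ has length $-o(N)$, so its total displacement over the $N$ blocks of duration $k$ is $o(N)$. Its positions at the ends of these blocks, rounded to integers, then have at most $C^N$ possibilities, where $C$ does not depend on $k$. By a union bound, half of the blocks have length at most $-\epsilon^2/k$. This is a contradiction. ∎

A slab on $[0,\epsilon]$ has a **spike** of height $M$ at $z$ if, with $U=[z-\delta,z+\delta]$:

- $\xi_0(z,[0,\epsilon])\le\epsilon^{-1/2}$;
- $\max_{x,y\in U}\mathcal M(x,0;y,\epsilon)\in[M-1,M+1]$;
- $\mathcal M(x,0;y,\epsilon)\le\lambda(|x-z|+|y-z|)-(y-x)^2/(2\epsilon)$ unless $x,y\in U$;
- $\mathcal M(x,0;x,\epsilon)\ge-\lambda(2|x-z|)$ for $x\notin U$.

Thus a spike acts as a point reward of size $M$.

**Lemma 3.3.** *For large $M$ there is $\epsilon\le M^{-10}$ such that a spike of height $M$ at a given point has probability at least $\exp(-M^C)$.*

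*Proof.* Take $z=0$ and a level $i$ with $r_i\asymp M^{-C_1}$, where $C_1$ is large. By Lemma 3.2 and (A4), with probability at least $c$ some path from $(0,0)$ to $(0,r_i)$ inside $[-\delta/4,\delta/4]$ has length at least $cq_i$. Let $N=\lceil M/(cq_i)\rceil$ and $\epsilon=Nr_i\le CMr_i^{1/4}$. Let $\mathbb P_k$ be the law on $[0,\epsilon]$ conditioned on this event in each of the first $k$ subslabs. Then $\mathbb P_k\le c^{-N}\mathbb P$.

The following statements fail with superpolynomially small probability. The conditioned subslabs still have good tails, so every subslab has $\xi_i\le\log^CM$. By (2.3), $\xi_0(0,[0,\epsilon])\le M\log^CM\le\epsilon^{-1/2}$. This gives the third spike condition when $|y-x|\ge2\epsilon^{1/4}\lambda(|x|+|y|)^{1/2}$. For the remaining pairs in the last two conditions, geodesics stay in $\{|x|\ge\delta/2\}$. There $\mathbb P_k$ agrees with $\mathbb P$ by (A5), so these conditions follow from (A4).

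Couple the laws $\mathbb P_k$ by replacing one subslab at a time. The maximum in the second condition is at most $1$ for $k=0$, is at least $M$ for $k=N$, and changes by at most $1$ at each step. So some $\mathbb P_k$ gives a spike probability at least $1/(4N)$. ∎

A **gate** consists of two spikes at the same location, separated by a slab with the event in Lemma 3.1.1. A slab $S$ is **calm** if $\xi_0(0,S)\le C_0$, where $C_0$ is chosen so that this has probability at least $0.9$ for $|S|\le9$.

**Lemma 3.4.** *Fix $A$. The probability that there are two disjoint leftmost geodesics from $[-\eta,\eta]\times\{0\}$ to $[-A,A]\times\{1\}$ tends to zero with $\eta$.*

*Proof.* It is enough to show that the leftmost geodesics from $(\pm\eta,0)$ to $(\pm A,1)$ meet. Take $n$ levels with spacing $s$, and let $\eta$ be smaller than $w_i$ for each of them.

At such a level $i$, let $g_\pm=\mathcal M(\cdot,4r_i;\pm A,1)$. By (2.4) and (A4), for every $p>0$ there is $K$ such that with probability $1-p$, in the units of level $i$,
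$$g_\pm(x)\le g_\pm(0)+K+x^2/100\quad\text{for all }x.$$
Independently of this, with probability $c(K)$ the time interval $[4\cdot2^{-s},4]$ contains a gate at $0$ with sufficiently tall spikes, and is calm elsewhere. If both events hold and $\xi_0(0,[0,4\cdot2^{-s}])\le1$, then both geodesics use the gate and meet.

The intervals used for the gates are disjoint. Revealing them backwards in time bounds the probability of not meeting by $2p+(1-c(K))^{n/2}+o(1)$ as $s\to\infty$. ∎

## 4 Competition in a slab

### 4.1 Definitions

A **state** for a time interval $[s_0,s_1]$ consists of an initial profile $F$, a **cut** $x_{s_0}\in\mathbb R$, and a final profile $g$. The **value** of a path is $F(\pi(s_0))+|\pi|+g(\pi(s_1))$. Let $V$ be the optimal value. The **slack** of a path is $V$ minus its value. The slack of a point is the least slack of a path through it. Put
$$F_t(y)=\max_x[F(x)+\mathcal M(x,s_0;y,t)],\qquad g_t(x)=\max_y[\mathcal M(x,t;y,s_1)+g(y)].$$

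A point $(y,t)$ is **red** if the leftmost path attaining $F_t(y)$ starts at or to the left of the cut, and **blue** otherwise. The red points at time $t$ form a half-line $(-\infty,x_t]$. The triple $(F_s,x_s,g_t)$ is a state for $[s,t]$, and it produces the same colors and slacks. Set
$$D_t=\sup_{y>x_t}(F_t+g_t)(y)-\max_{y\le x_t}(F_t+g_t)(y).$$
Then $|D_t|$ is the deficit of the losing color, and it is nondecreasing in $t$.

Suppose $|D_s|\le\omega<|D_t|$. Take a nearly best point of the losing color at time $s$, and extend it by leftmost geodesics in both directions. This path has changed color by time $t$. Pair it with the leftmost geodesic to its position at time $t$, continued in the same way. We get two paths of slack at most $2\omega$, which have opposite colors up to time $s$ and agree from time $t$ on. We call them a **fork** in $[s,t]$.

In the rest of this section the time interval is $[0,9]$ and the cut is $0$. A state is **$K$-regular** if
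$$F(x)-F(0),\ g(x)-g(0)\le K+x^2/100\ \text{ for all }x,\qquad F(x)-F(0)\ge-K\ \text{ for }|x|\le2 .$$
We take $K$ large, normalize $F(0)=g(0)=0$, and set $B=K^2$ and $R=K^4$. Regularity allows strong competitors far away. We account for them by the ceiling event
$$\mathrm{Far}=\{\text{every path inside }\{|x|\ge2R\}\text{ has value at most }K\}.$$
Its probability appears in both of the bounds below.

### 4.2 Funnels

A **germ** consists of the lengths of paths in $[-R,R]\times[2,8]$, together with a real number $v$. The lengths determine gate points $p_-,p_+$ near $-B,B$ between times $2$ and $3$, and a gate point $p_0$ near $0$ between times $6$ and $7$, whenever these exist. The exact times are specified in the next proof. For a configuration, we take $v=F(p_+)-F(p_-)$, where $F(y,t)=F_t(y)$.

Given $\omega\in(0,1)$, a configuration is a **funnel** if:

- **(F1)** $|D_4|\le\omega<|D_5|$.
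- **(F2)** All paths of slack at most $1$ stay in $[-R,R]$.
- **(F3)** The point $p_-$ is red and $p_+$ is blue. For each point of slack at most $1$ at a time in $[3.5,5.5]$, the leftmost geodesic to it passes through $p_-$ or $p_+$, and an optimal continuation passes through $p_0$.

**Proposition 4.1.** *There is a probability measure $\nu$ on germs, not depending on the state, such that for every $K$-regular state and every $\Psi\ge0$,*
$$\mathbb E[\Psi(\mathrm{germ});\ \mathrm{funnel}]\ge e^{-K^C}\,\omega\,\mathbb P(\mathrm{Far})\,\nu(\Psi).$$

*Proof.* **Step 1: Planting.** Let $M=R^3$. Place spikes of height $M$:

- at $\pm1$ at time $0$;
- at $\pm B$ at times $1,2,3$;
- at $0$ at times $4\frac14,4\frac34,6,7$.

A pair of spikes uses two consecutive thin slabs, so a path can collect only one of the pair. Require the slabs in between to be calm. Require also that the spikes at times $(2,3)$, $(4\frac14,4\frac34)$ and $(6,7)$ form gates. By Section 3 and (A1), this **planted event** has probability at least $e^{-K^C}$.

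For $\theta\in[-1,1]$, shear the slab $[0,1]$ by $\theta$ and the slab $[1,2]$ back again. The result $\mathcal M^\theta$ has the law of $\mathcal M$. In the original coordinates, the shear adds
$$2\theta\big(\pi(0)-2\pi(1)+\pi(2)\big)-2\theta^2$$
to the value of a path $\pi$.

**Step 2: Geometry on the planted event.** Consider the best path through a sequence of eight spikes, one at each listed time. Up to an error of $B/10$, its value is $8M$, minus the energy $\int\dot\pi^2$ of the polygonal line through their centers, plus the shear term.

Starting from the spike on the wrong side costs $4B$ in energy, and changing sides later costs order $B^2$. A path that meets $[-2R,2R]$ and misses a spike has value at most $7M+CR^2$. A path that collects eight spikes and leaves $[-R,R]$ has value at most $8M-cR^2$. Hence $\mathcal M^\theta$ lies in the ceiling event
$$E_1=\{\text{every path meeting }\{R<|x|<2R\}\text{ has value at most }8M-B^3\}.$$

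In the problem confined to $[-R,R]$, the optimum is at least $8M-CB^2$. Every path of slack at most $1$ follows the left chain of spikes or the right one, and the gates give (F3). The gate at times $(4\frac14,4\frac34)$ gives all nearly optimal points at time $5$ the same color, so $|D_5|\ge1$. At time $4$ the two chains have opposite colors. So $D_4=v-v_0$, where $v_0=\mathcal M(p_-;p_0)-\mathcal M(p_+;p_0)\in[-B,B]$.

**Step 3: The tie.** As a function of $\theta$, $v$ is $5B$-Lipschitz and within $B/2$ of $-4\theta B$. So the image of Lebesgue measure under $\theta\mapsto v$ has density at least $1/(5B)$ on $[v_0-\omega,v_0+\omega]$.

Let $\nu$ be the law of the lengths in $[-R,R]\times[2,8]$ given the planted event, with $v$ uniform in this interval. Let $E_0\in\mathcal F_{[-R,R]}$ be the event that the confined problem satisfies (F1) and (F3) and has optimum at least $8M-CB^2$. Averaging over $\theta$ gives
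$$\mathbb E[\Psi;E_0\cap E_1]\ge e^{-K^C}\omega\,\nu(\Psi),$$
where the germ is computed in the confined problem. Finally, $E_0\cap E_1\cap\mathrm{Far}$ is a funnel with the same germ. Apply (A5). ∎

### 4.3 The matching upper bound

Call the slab **$(N,\eta)$-simple** if the following hold.

- Leftmost geodesics on $[0,2]$ with endpoints in $[-2B,2B]$ take at most $N$ values at time $1$. The same holds for $[7,9]$ and time $8$.
- There are no two disjoint leftmost geodesics from $[-\eta,\eta]\times\{0\}$ to $[-2B,2B]\times\{1\}$.

By Lemmas 3.1 and 3.4, suitable $N,\eta$ make this as likely as we wish.

**Proposition 4.2.** *Fix a $K$-regular state. Let $E$ be the event that the slab is $(N,\eta)$-simple, $\xi_0(0,[0,9])\le K$, $V\le K$, and there is a fork in a subinterval of $[4,5]$ whose paths meet within distance $K+1$ of $0$. Then*
$$\mathbb P(E)\le2N^3\eta^{-1}\,\omega\,\mathbb P(\mathrm{Far}).$$

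*Proof.* On $E$ the event $\mathrm{Far}$ holds, and by regularity both paths stay in $[-CK,CK]$. Let $y_-<y_+$ be their positions at time $1$, and let $y$ be their common position at time $8$. Then
$$\big|F_1(y_+)-F_1(y_-)+\mathcal M(y_+,1;y,8)-\mathcal M(y_-,1;y,8)\big|\le2\omega.\tag{4.1}$$
The paths are disjoint on $[0,1]$ and start on opposite sides of $0$. So their starting points are at least $\eta$ apart.

Now shear the whole slab by $\theta\in[0,1]$, and suppose that the sheared slab is in $E$. In the original coordinates, (4.1) holds with $F(x)$ replaced by $F(x)+2\theta x$. All its terms can be computed using paths in $[-R,R]$. The points $y_-,y_+,y$ belong to lists of at most $N$ points that do not depend on $\theta$: the midpoints of confined leftmost geodesics with endpoints in $[-B,B]$.

For a fixed triple, the confined expression in (4.1) is nondecreasing in $\theta$, by the ordering of geodesics. Its derivative is almost everywhere twice the distance between the two starting points. So it lies in $[-2\omega,2\omega]$ with derivative at least $2\eta$ only on a set of measure at most $2\omega/\eta$.

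Thus, apart from a null set, $\theta$ lies in an $\mathcal F_{[-R,R]}$-measurable set of measure at most $2N^3\omega/\eta$. For each $\theta$, the event $\mathrm{Far}$ for the sheared slab is independent of this set. Integrate over $\theta$ and use (A2). ∎

## 5 Inserting a gap

### 5.1 The ratio theorem

Let $J$ be large, and put $\omega=q_J$ and $T_0=2^{100J}$. Fix $A$. A **test problem** consists of:

- a function $f$ with values in $[-A,A]$ on a finite subset of $[-A,A]$, equal to $-\infty$ elsewhere;
- a cut $x_0$ that splits this set into two nonempty parts and has distance at least $1/A$ from it;
- a continuous weight $0\le G\le A$ supported in $[-A,A]$;
- a time $T\in[T_0,T_0+1]$.

For $a\in\mathbb R$, consider the state on $[0,T]$ with $F=f+a\mathbf 1_{x>x_0}$ and $g=0$. Let $\mathbb Q=G(a)\,da\otimes\mathbb P$. For $m>0$ define
$$V^m_t=\max\Big(\max_{y\le x_t}[F_t(y)+g_t(y)],\ \sup_{y>x_t}[F_t(y)+g_t(y+m)]\Big).$$
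This is the optimal value when the blue part of the profile is moved right by $m$ at time $t$. Since $g=0$, we have $V^m_T=V$.

**Theorem 5.1.** *For large $J$ there are a level $J'\in[0.6J,0.8J]$ and a number $\kappa\ge e^{-(\log J)^C}q_{J'}^2$ such that, with $m=w_{J'}$,*
$$\mathbb Q[V_0^m-V]=\kappa\Big(\frac{\mathbb Q(|D_0|\le\omega)}{2\omega}+o(1)\Big).$$
*The numbers $J',\kappa$ do not depend on the test problem, and the error is uniform over test problems for each $A$.*

Until Lemma 5.6, $J'$ is any level in this range and $m=w_{J'}$. An error is **negligible** if its $\mathbb Q$-mean is $O(2^{-N_0J})$, where $N_0$ is a sufficiently large fixed constant. All sums below have at most $2^{CJ}$ terms, and all variables $V^m_t$ have second moments at most $2^{CJ}$, with $C$ absolute.

Let $\mathcal G$ be the event that $\xi_i(z,S)\le J^C$ for all $-101J\le i\le2J$, $|z|\le T^2$, and $S\subset[0,3T]$ with $|S|\le2^{10}r_i$. Then $\mathbb P(\mathcal G^c)\le e^{-J^2}$. On $\mathcal G$, nearly optimal paths stay in $|x|\le J^CT^{7/8}$. Lemma 2.4 and (2.4) give the following for $0\le i\le2J$, up to time $T-r_i$.

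- **(G1)** A path of slack at most $J^Cq_i$ moves at most $J^{C'}w_i$ in time $r_i$.
- **(G2)** Within distance $J^Cw_i$ of such a path, and for $t\ge r_i$, both $F_t$ and $g_t$ vary by at most $J^{C'}q_i$.

For $F_t$, the lower bound comes from rerouting the path and the upper bound from $F_t+g_t\le V$.

Let $L=\lceil C\log J\rceil$, with $C$ so large that these powers of $J$ are small compared to $q_j/q_{j+L}$ and $w_j/w_{j+L}$.

For a dyadic interval $I$ of length $r_j$, let $I^+$ be the concentric interval of length $9r_j$. The slabs outside $I^+$, together with $a$, determine a state $\mathsf b_I$ for $I^+$. We apply Section 4 to it in the units of level $j$, centered at its cut, so that $I$ becomes $[4,5]$. Define
$$k_I=\mathbb E[V^m_{\min I}-V^m_{\max I}\mid\mathsf b_I],\qquad H_I=\mathbb P\big(|D_{\min I}|\le\omega<|D_{\max I}|\ \big|\ \mathsf b_I\big).$$
We call $k_I$ the **gain** in $I$. When the event in $H_I$ occurs, we say that the **tie breaks** in $I$.

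Let $\mathcal T=[r_{\lfloor J/20\rfloor},T_0-1]$. The next lemma shows that gains are nonnegative and local, and that only times in $\mathcal T$ matter.

**Lemma 5.2.** *Let $k[s,t]=\mathbb E[V_s^m-V_t^m\mid F_s,x_s,g_t]$. The following hold up to negligible errors.*

1. *$k[s,t]\ge0$ for $s<t\le T_0-1$.*
2. *If $[s,t]\subset\mathcal T$ has length $r_{J'}$, then*
$$|k[s,t]|\le J^Cq_{J'}\,\mathbb P\big((x_s,s)\text{ has slack at most }J^Cq_{J'}\mid F_s,x_s,g_t\big).$$
3. *The mean gain outside $\mathcal T$ is $O(J^C2^{-6J})$. So is the $\mathbb Q$-measure of the event that $|D_0|\le\omega$ but the tie does not break in $\mathcal T$.*

*Proof.* Write $S(x,y)=\mathcal M(x,s;y,t)$ and define
$$A_-=\sup_{x\le x_s,\,y}[F_s(x)+S(x,y)+g_t(y)],$$
$$A_+=\sup_{x>x_s,\,y}[F_s(x)+S(x,y)+g_t(y+m)],$$
$$A'_+=\sup_{x>x_s,\,y}[F_s(x)+S(x+m,y)+g_t(y)].$$
Then $V_s^m=\max(A_-,A_+')$ and $V^m_t\le\max(A_-,A_+)$. Given the state, $A_+$ and $A'_+$ have the same law.

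For 1, subdivide so that $t-s\le r_{2J}$. On $\mathcal G$, the relevant paths then move less than $m/3$. So we may confine the paths in $A_-$ and $A_+'$ to half-lines at positive distance, and those in $A_+$ to the corresponding translate. By (A5), $A_-$ and $A'_+$ are then independent, while the events $\{A_-\le u\}$ and $\{A_+\le u\}$ are positively correlated. Hence $\max(A_-,A_+')$ stochastically dominates $\max(A_-,A_+)$.

For 2, note that on $\mathcal G$ the state determines the slack of the cut up to $J^Cq_{J'}$. If this slack is larger than a suitable $J^Cq_{J'}$, then (G1) and (G2) show that all relevant paths stay at distance $2m$ from $x_s$ during $[s,t]$. In that case $V^m_t=\max(A_-,A_+)$, and both pairs are independent after confinement. So the gain vanishes. Otherwise use $|V^m_s-V^m_t|\le J^Cq_{J'}$, which follows from (2.4).

For 3, by (G1) the nearly optimal paths from the two parts of $f$ stay apart before $\mathcal T$. So no tie breaks there, and the gain vanishes as in part 2.

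At time $s=T_0-1$, put $X=T_0^{15/16}$. If $|x_s|>X$, the remaining gain vanishes for the same reason, and $|D_s|>\omega$. By the quadrangle inequality, the set of $a$ with $|x_s|\le X$ has measure at most
$$\mathcal M(A,0;2X,s)+\mathcal M(-A,0;-2X,s)-\mathcal M(A,0;-2X,s)-\mathcal M(-A,0;2X,s).$$
By (A2), this has mean $16AX/s=O(2^{-6J})$. ∎

### 5.2 Most levels are regular

For a point $(z,t)$ and $0\le l<J$, let $\xi^\circ_l$ be the larger of the values $\xi_l(z,S)$ for the two intervals $S=t\pm[r_{l+1},r_l]$. Let $\xi^\circ_J=\xi_J(z,[t-r_J,t+r_J])$. These variables are independent. Put $\beta=\min(\alpha/2,1/32)$, and call level $j$ **$K$-tame** at $(z,t)$ if
$$\xi_l^\circ\le K2^{\beta|l-j|}\qquad\text{for all }0\le l\le J.$$

Off a negligible event, $\sum_l(\xi_l^\circ)^{c}\le CJ$ simultaneously for all $(z,t)\in w_J\mathbb Z\times r_J\mathbb Z$ with $|z|,|t|\le T$. This follows from (A4), an exponential moment and a union bound. A value $\xi^\circ_l>K$ spoils at most $C(1+\log(\xi^\circ_l/K))$ levels. So at every such point and for every $K\ge1$,
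$$\text{at most }CJK^{-c}\text{ levels in }[0,J]\text{ are not }K\text{-tame}.\tag{5.1}$$

Suppose that $\mathcal G$ holds, $j\in[J/10,J]$ is $K$-tame at $(z,t)$, and $I\subset\mathcal T$ is a level-$j$ interval containing $t$. Suppose also that two paths of slack at most $q_j$ pass within $w_J$ of $(z,t)$, and have the cut between them at the start of $I^+$. We claim that, in the units and normalization of Section 4,
$$\mathsf b_I\text{ is }K^C\text{-regular},\qquad\xi_0(0,[0,9])\le K^C,\qquad V\le K^C,\qquad|z|\le K^C.\tag{5.2}$$

Indeed, (2.3) gives $\xi_i(z,[t-r_i,t+r_i])\le CK^22^{(j-i)/16}$ for $0\le i\le j$. Apply Lemma 2.4 with $i_0=0$, using (G1) for the initial bound. This controls both paths after time $t$. It also controls them before time $t$, since a sharp turn at time $t$ is too costly. So they stay within $K^C$ of $z$ during $[-200,200]$, and the cut is within $K^C$ of $z$ too.

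Let $\pi$ be one of the paths. The inequality
$$F(x)+\mathcal M(x,0;\pi(200),200)+g_{200}(\pi(200))\le V$$
gives the upper bound on $F$. The symmetric inequality at time $-191$ gives the upper bound on $g$. Rerouting $\pi$ on $[-1,0]$ and $[9,10]$ gives lower bounds on $F$ and $g$ near $0$. This proves (5.2).

**Lemma 5.3.** *For $I\subset\mathcal T$ of level $\lfloor J/2\rfloor$, up to a negligible error,*
$$0\le k_I\le\Lambda H_I,\qquad\text{where }\Lambda=\exp(J^{1-c})\,q_{J'}^2/\omega .$$

*Proof.* Split $I$ into intervals of level $J'$ and apply Lemma 5.2. Suppose that the cut $(x_s,s)$ has slack at most $J^Cq_{J'}$. The optimal paths through it and through a blue point very close to it have the cut between them at all earlier times.

Take $K=J^{c_1}$, with $c_1$ so small that the constant in Proposition 4.1 for $K^C$-regular states is at least $e^{-\sqrt J}$. By (5.1), there is a $K$-tame level $j\in[J'-J^{1-c_2},J'-L]$ at the nearest grid point. By (5.2), the level-$j$ interval $I'$ containing $[s,s+r_{J'}]$ has a $K^C$-regular state, and its event $\mathrm{Far}$ holds. Therefore
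$$k_I\le\sum_j\sum_{I'\subset I}2^{J'-j}J^Cq_{J'}\,\mathbb E\big[\mathbf 1(\mathsf b_{I'}\text{ is }K^C\text{-regular})\,\mathbb P(\mathrm{Far}\mid\mathsf b_{I'})\ \big|\ \mathsf b_I\big].$$
By Proposition 4.1, the expression inside the expectation is at most $e^{\sqrt J}(q_j/\omega)H_{I'}$. For each $j$ we have $\sum_{I'}\mathbb E[H_{I'}\mid\mathsf b_I]=H_I$. ∎

Let $Z\le C\omega$ be the $\mathbb Q$-measure of the event that the tie breaks in $\mathcal T$. Assume for now that $Z\ge4^{-J}$, and let $\mathsf P$ be $\mathbb Q$ conditioned on this event. Let $I_j$ be the level-$j$ interval in which the tie breaks. Let $\mathcal H_j$ be generated by $a$, $I_j$ and the slabs outside $I_j^+$. This is a filtration. Given $\mathcal H_j$, the slab on $I_j^+$ has law $\mathbb P$ conditioned on the tie breaking in $I_j$.

Call level $j$ **clean** if:

- $\mathsf b_{I_j}$ is $K_0$-regular and the slab on $I_j^+$ is $(N,\eta)$-simple;
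- the cut at the start of $I_{j+L}^+$ lies in $[-K_0,K_0]$;
- after replacing $\mathcal M$ on $I_{j+L}^+$ by $-(y-x)^2/(t-s)$, we have $\xi_0(0,[0,9])\le K_0-1$ and $V\le K_0-1$.

This event is $\mathcal H_{j+L}$-measurable. On $\mathcal G$, the replacement changes the last two quantities by $o(1)$, and the fork in $I_{j+L}$ meets within $o(1)$ of the cut at the start of $I^+_{j+L}$. So Proposition 4.2 gives
$$H_{I_j}\,\mathsf P(j\text{ is clean},\ \mathcal G\mid\mathcal H_j)\le C\frac{\omega}{q_j}\,\mathbf 1(\mathsf b_{I_j}\text{ is }K_0\text{-regular})\,\mathbb P(\mathrm{Far}\mid\mathsf b_{I_j}).\tag{5.3}$$

**Lemma 5.4.** *There are constants $K_0,N,\eta$ such that, off a negligible event, at most $J/100$ levels in $[J/10,0.8J]$ are not clean.*

*Proof.* Apply (5.1) and (5.2) to the fork in $I_J$. For large $K_0$, this gives everything except simplicity at all but $J/200$ levels.

For simplicity, fix $a$ and a nested sequence of dyadic intervals. The slabs $[0,2]$ and $[7,9]$ of the different levels have disjoint interiors. Each is tested around a cut that is determined by earlier times. So, given the past, each test fails with probability at most $p$, where $p$ can be made arbitrarily small by the choice of $N,\eta$. Use a binomial bound and a union bound over the sequences of intervals. ∎

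### 5.3 The ideal problem

From now on funnels use $K=K_0$. A germ defines an **ideal problem**: paths start at $p_-$ with value $0$ or at $p_+$ with value $v$, stay in $[-R,R]$, and end at $p_0$. The two sources are red and blue. For a funnel on $I^+$ and a dyadic $I'\subset I$ that is $L$ levels smaller, the ideal problem gives a state $\hat{\mathsf b}_{I'}$. This state is a function of the germ.

**Lemma 5.5.** *Consider a configuration in $\mathcal G$ with a funnel at a level $j\le J'-L$, and let $I'$ be as above. Put a fresh slab on $I'^+$. Except with probability $e^{-J^2}$, the states $\mathsf b_{I'}$ and $\hat{\mathsf b}_{I'}$ give the same values of $V_t^m-V$ and $\min(|D_t|,q_j/4)$ for all $t\in I'^+$.*

*Proof.* We may assume that the fresh slab satisfies the bounds in $\mathcal G$. It then changes the best value through any relevant pair of endpoints by at most $J^Cq_{j+L}=o(q_j)$. So a path with new slack at most $q_j/2$ enters and leaves $I'^+$ at points with old slack at most $q_j$.

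By (F2) and (F3), the two states have the same profiles and colors at such points, up to additive constants. Elsewhere the ideal profiles are no larger. This proves the claim for $D_t$. By (G2), the points $y$ and $y+m$ that determine $V_t^m$ have slack $o(q_j)$, which proves the claim for $V^m_t$. ∎

Fix a **reference problem** with two sources at distance one, $T=T_0$, and $G=1$ on an interval so large that $Z\ge\omega$.

**Lemma 5.6.** *There is $J'\in[0.6J,0.8J]$ such that the reference problem satisfies*
$$\mathbb Q[V_0^m-V]\ge e^{-L^C}q_{J'}^2.$$

*Proof.* **Step 1: Many good states.** By Lemma 5.4, some $j\in[0.6J,0.7J]$ has $\mathsf P(j\text{ is clean},\mathcal G)\ge1/2$. Set $J'=j+L$. By (5.3),
$$\sum_{I\text{ of level }j}\mathbb Q\big[\mathbf 1(\mathsf b_I\text{ is }K_0\text{-regular})\,\mathbb P(\mathrm{Far}\mid\mathsf b_I)\big]\ge cq_j .$$
Apply Proposition 4.1 with tie width $q_{J'}$ in place of $\omega$. We obtain funnels of total $\mathbb Q$-mass at least $cq_{J'}$, with germs distributed as $\nu$. In each, let $I'$ be the level-$J'$ interval in which this wider tie breaks.

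The planted event now has probability bounded below. So with $\nu$-probability tending to one, the germ comes from a landscape with $\xi_i\le L^C$ at all levels $j\le i\le J'$, throughout the funnel. The proofs of (G1) and (G2) then apply to the ideal problem with $L$ in place of $J$.

Pass to the units of level $J'$, in which $m=1$. We conclude that for some $K=L^C$, the state $\hat{\mathsf b}_{I'}=(F,0,g)$ is $K$-regular, $F=-\infty$ outside $[-2^{CL},2^{CL}]$, and
$$F(x)+g(y)\le K+(y-x)^2/100,\qquad F(0)=g(0)=0.\tag{5.4}$$

**Step 2: A spike in the gap.** Let $s=K^{-2}$ and $M=K^3$. Let $E$ be the event that a spike of height $M$ at $1/2$ starts at time $s$, and that the rest of $[s,9]$ is calm. Then $\mathbb P(E)\ge e^{-K^C}$. Let $\xi=1+\xi_0(0,[0,s])$, which is independent of $E$.

On $E$, a path from $(0,0)$ can collect the spike, so $V_0^m\ge M-CK^2\xi$. If $\xi\le K$, regularity gives $|x_s|\le1/4$. After the shift at time $s$, the spike then lies in the empty gap $(x_s,x_s+1)$ and cannot be collected. By (5.4),
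$$V_s^m\le CK\xi^2+(M+1)\mathbf 1(\xi>K).$$
Hence $\mathbb E[V_0^m-V_s^m;E]\ge e^{-K^C}$ for the ideal state.

By Lemma 5.5, the same holds for $\mathsf b_{I'}$. By Lemma 5.2.1, the contributions of $E^c$ and of $[s,9]$ are nonnegative up to negligible errors. Sum over $I'$ and undo the rescaling. Almost every time belongs to at most nine intervals $I'^+$. ∎

### 5.4 The coupling

*Proof of Theorem 5.1.* Take $J'$ from Lemma 5.6 and let $j_1=\lfloor J/2\rfloor$. For a test problem with $Z\ge4^{-J}$, define
$$Y=\min\big(k_{I_{j_1}}^+/H_{I_{j_1}},\ \Lambda\big).$$
By Lemmas 5.2 and 5.3,
$$\mathbb Q[V_0^m-V]=Z\,\mathsf EY+O(J^C2^{-6J}).\tag{5.5}$$
In the same way, for $J/10\le j\le j_1$ we have $\mathsf E[Y\mid\mathcal H_j]=k_{I_j}/H_{I_j}$ up to a negligible error. We will show that any two such problems satisfy
$$|\mathsf EY-\mathsf E'Y'|\le\Lambda e^{-cJ/L}+2^{-5J}.\tag{5.6}$$

Call level $j$ **good** if $\mathsf P(j\text{ is clean}\mid\mathcal H_j)\ge1/2$. Cleanness is $\mathcal H_{j+L}$-measurable, so Azuma's inequality applies along each residue class modulo $L$. Together with Lemma 5.4, it shows that at most $J/20$ levels in $[J/10,j_1]$ are not good, except with probability $e^{-cJ/L}$.

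At a good level, off a negligible event, (5.3) bounds $H_{I_j}$ by $C(\omega/q_j)\mathbb P(\mathrm{Far}\mid\mathsf b_{I_j})$. Dividing the bound in Proposition 4.1 by this gives
$$\mathsf E[\Psi(\mathrm{germ});\ \mathrm{funnel}\mid\mathcal H_j]\ge c\,\nu_j(\Psi),\tag{5.7}$$
where $\nu_j$ depends on neither the problem nor the state.

Reveal the two filtrations together, starting at level $\lceil J/10\rceil$. If the current level $j$ is not good for both problems, advance each by one level independently. If it is good for both and $j\le j_1-L$, make an **attempt**. That is, use (5.7) to couple the two slabs so that with probability at least $c$ they are funnels with the same germ. Then keep only the information in $\mathcal H_{j+L}$ and $\mathcal H'_{j+L}$. Given everything kept, each problem still has its own conditional law.

Call the attempt successful if
$$\big|\mathsf E[Y\mid\mathcal H_{j+L}]-\mathsf E'[Y'\mid\mathcal H'_{j+L}]\big|\le2^{-5J}.$$
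When the germs agree, the ties break in corresponding intervals of level $j+L$. On $\mathcal G$, Lemma 5.5 shows that the two values of $k$, and the two values of $H$, differ by at most $e^{-cJ^2}$. Values $H<2^{-300J}$ have $\mathsf P$-probability at most $2^{-100J}$. So each attempt succeeds with conditional probability at least $c/2$, outside exceptional events of total probability $O(2^{-J})$.

Stop at the first success. An attempt uses $L$ levels, and with probability $1-e^{-cJ/L}$ at least $J/4$ of the available levels are good for both problems. So the probability of never succeeding is at most $e^{-cJ/L}$. Optional stopping and $0\le Y,Y'\le\Lambda$ give (5.6).

Let $\kappa=2\omega\,\mathsf EY$ for the reference problem. Lemma 5.6 and (5.5) give $\kappa\ge e^{-L^C}q_{J'}^2$. Since $J/L\gg J^{1-c}+L^C$ and $q_{J'}^2\ge c2^{-1.2J}$, the errors in (5.5), and $\omega$ times those in (5.6), are $o(\kappa)$. With Lemma 5.2.3, this proves the theorem when $Z\ge4^{-J}$. If $Z<4^{-J}$, both sides are $o(\kappa)$ by Lemma 5.3. ∎

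## 6 Brownian motion is stationary

For an initial condition $h_0$, write $h_t(y)=\max_x[h_0(x)+\mathcal M(x,0;y,t)]$.

**Proposition 6.1.** *There is $\sigma>0$ with the following property. If $h_0$ is a two-sided Brownian motion with variance $\sigma^2$ and drift $\theta$, then so is $h_t-h_t(0)$, and*
$$\mathbb E[h_t(0)-h_0(0)]=t\theta^2/4.\tag{6.1}$$
*Moreover, $q_i\le r_i^{1/3-o(1)}$ along a sequence $i\to\infty$.*

*Proof.* Let $g^T(x)=\max_y\mathcal M(x,0;y,T)$ and $B_T=g^T-g^T(0)$. By (2.4) and stationarity, the functions $B_T$ are tight, and $\sup_x|B_T(x)|/(1+|x|)^{3/2}$ has good tails uniformly in $T$.

Fix $k$. For points $x_1\le\dots\le x_k$ with gaps $y_l=x_{l+1}-x_l$, define
$$u_T(\mathbf y,\mathbf a)=\mathbb E\max_i[a_i+B_T(x_i)].$$
Fix $l$, put the cut in the $l$th gap, and add $a$ to all heights on its right. Write $u_T(y,a)$ for the resulting function of $y=y_l$ and $a$. We have $D_0=a-X$, where $X$ does not depend on $a$, and $\partial_a^2u_T$ is the law of $X$. So for smooth $G$, Theorem 5.1 reads
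$$\int G(a)\,[u_T(y+m,a)-u_T(y,a)]\,da=\kappa\Big(\int G''(a)\,u_T(y,a)\,da+o(1)\Big).\tag{6.2}$$
The error is uniform for $y$ in compact subsets of $(0,\infty)$.

First take $k=2$ and $G=1$ on a large interval, and sum (6.2) over $y\in[1,2]\cap m\mathbb Z$. The left side stays bounded, so $\kappa/m$ is bounded. Since $m=\sqrt{r_{J'}q_{J'}}$, the lower bound on $\kappa$ gives $q_{J'}\le r_{J'}^{1/3-o(1)}$.

Pass to a subsequence with $2\kappa/m\to\sigma^2\ge0$. Fix $t\in[0,1]$, and let $B$ be any subsequential limit of $B_{T_0+t}$. Summing (6.2) shows that the corresponding function $u$ is a weak solution of
$$\partial_yu=\tfrac12\sigma^2\partial_a^2u .$$
It is continuous up to $y=0$ and Lipschitz in $a$, so it is given by Gaussian convolution. Doing this for each gap shows that $u$ agrees with the same function for Brownian motion of variance $\sigma^2$. Its gradient in $\mathbf a$ determines the law of the increments. So $B$ is this Brownian motion.

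The profile $g^{T_0+t}$ is obtained from a copy of $g^{T_0}$ by composing with an independent slab of duration $t$. Passing to the limit and reversing time proves invariance for $\theta=0$.

If $\sigma=0$, then $g^1$ is a constant function. By (A4) and (A5), its values at distant points are nearly independent, so it is a deterministic constant. Then $g^n=ng^1$, while $g^n(0)=o(n)$ by (A3) and (A4). So $g^1=0$, contradicting Lemma 3.2.

Finally, for $\theta=0$ the left side of (6.1) is additive in $t$ and $o(t)$, so it vanishes. The case of general $\theta$ follows by shearing. ∎

## 7 Identification of the limit

Let $\mathcal L_\sigma=a^2\mathcal L(x/a,s;y/a,t)$, where $2a^3=\sigma^2$. We use the following standard facts. The landscape $\mathcal L_\sigma$ satisfies (A1)–(A4) with $q_i=r_i^{1/3}$ [DOV]. It satisfies the independence in (A5), as a limit of i.i.d. last passage percolation [DV]. It satisfies the conclusion of Proposition 6.1 [MQR, DV].

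Let $\mathsf m$ be the law of driftless Brownian motion of variance $\sigma^2$, with its height at $0$ distributed as Lebesgue measure. Both evolutions preserve $\mathsf m$. For $\mathcal L_\sigma$ started from $\mathsf m$,
$$(h_0,h_t)\overset d=(-h_t,-h_0).\tag{7.1}$$
This is the limit of the time reversal identity for stationary TASEP.

We also use the following characterization.

**Theorem** ([DZ]). *Let $\mathcal M$ be a random continuous function on $\mathbb R^4_\uparrow$ with independent increments that satisfies the reverse triangle inequality. Suppose that for all $s<t$ and all real functions $f,g$ on finite sets, $\max_{x,y}[f(x)+\mathcal M(x,s;y,t)+g(y)]$ has the same law as for $\mathcal L$. Then $\mathcal M\overset d=\mathcal L$.*

Let $\tau=r_i$ tend to zero along the sequence in Proposition 6.1. Fix a small $\epsilon>0$ and set
$$\rho=\tau^{2/3-\epsilon},\qquad\Delta=\tau^{2/3-6\epsilon},\qquad\eta=\tau^{1/3-4\epsilon}.$$
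An error is **tiny** if it is $O(\exp(-\tau^{-c}))$.

### 7.1 Switching between two times

**Lemma 7.1.** *Evolve a driftless Brownian motion $h_0$ of variance $\sigma^2$ by $\mathcal M$ or by $\mathcal L_\sigma$. For $x\le x'$, the two laws of*
$$\Big(h_\tau(x)-h_0(x-\Delta),\quad(h_\tau-h_\tau(x))|_{[x,x']},\quad h_0(x'+\Delta)-h_\tau(x')\Big)$$
*are at tiny total variation distance.*

*Proof.* Let $\chi=h_\tau-h_0$. By (A4), off an event of tiny probability, $|\chi(z)|\le\tau^{1/3-\epsilon}$ and $\chi(z)$ is attained by a path within distance $\rho$ of $z$. This remains true if $h_0$ has drift $O(\rho^{-1/2})$. So we may treat $\chi(z)$ as a bounded function of $\mathcal F_{[z-\rho,z+\rho]}$ and of the increments of $h_0$ on this interval. All identities below hold up to tiny errors.

Put
$$X=h_\tau(x)-h_0(x-10\rho),\qquad X'=h_0(x'+10\rho)-h_\tau(x').$$
The first and third coordinates in the lemma are $X$ and $X'$ plus independent Gaussians of variance $\sigma^2(\Delta-10\rho)$. By Fourier inversion, it is enough to identify $\mathbb E[e^{ikX}\Psi e^{ik'X'}]$ for $|k|,|k'|\le\tau^{-1/3+2\epsilon}$, uniformly over functions $|\Psi|\le1$ of the middle coordinate. For these frequencies, all characteristic functions that we divide by below are close to $1$.

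**Step 1: Independence.** Let
$$X_1=h_0(x-10\rho)-h_\tau(x-20\rho),\qquad X_1'=h_\tau(x'+20\rho)-h_0(x'+10\rho).$$
By locality, $X_1$, $X_1'$ and $(X,\Psi,X')$ are independent. Since $h_\tau$ is Brownian, $X+X_1$, $\Psi$ and $X'+X_1'$ are independent too. Cancelling the characteristic functions of $X_1$ and $X_1'$ gives
$$\mathbb E[e^{ikX}\Psi e^{ik'X'}]=\mathbb Ee^{ikX}\;\mathbb E\Psi\;\mathbb Ee^{ik'X'}.$$

**Step 2: The law of $X$.** Take $x=0$, let $\phi(k)=\mathbb Ee^{ikX}$, and write $X=Z_0+\chi(-5\rho)+Z_1$, where
$$Z_0=h_0(-5\rho)-h_0(-10\rho),\qquad Z_1=h_\tau(0)-h_\tau(-5\rho).$$
The Gaussian $Z_0$ is independent of $X-Z_0$, so $\mathbb E[Z_0e^{ikX}]=5\rho\sigma^2ik\,\phi(k)$. The same formula holds for $Z_1$, as we see by replacing $X$ with the Brownian increment $X+X_1$.

For the middle term, let $N=h_0(-3\rho)-h_0(-7\rho)$. By locality,
$$\mathbb E[\chi(-5\rho)e^{ikX}]=\Phi(ik)\phi(k),\qquad\Phi(z)=\mathbb E[\chi(-5\rho)e^{zN}]/\mathbb Ee^{zN}.$$
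The function $\Phi$ is analytic and bounded on $|z|\le\rho^{-1/2}$. On the real diameter, the Cameron–Martin formula and (6.1) give $\Phi(z)=\tau\sigma^4z^2/4$. By the two-constants theorem this holds, with a tiny error, on the disc of half the radius. Therefore
$$\phi'(k)/\phi(k)=-10\rho\sigma^2k-i\tau\sigma^4k^2/4$$
for both evolutions. The variable $X'$ is treated in the same way. ∎

### 7.2 One time step

Let $\ell$ be upper semicontinuous and $u$ lower semicontinuous. Let $\Gamma_{\mathcal M}(\ell,u)$ be the measure of the event $\{h_0\ge\ell,\ h_\tau\le u\}$ when $h_0\sim\mathsf m$ evolves by $\mathcal M$. Define $\Gamma_{\mathcal L}$ in the same way using $\mathcal L_\sigma$.

Call $\ell$ **confining** if $\ell(x)\le\tau^{-\epsilon}-cx^2$ for all $x$, and $\ell\ge-\tau^{-\epsilon}$ at some point of a fixed bounded set.

**Lemma 7.2.** *Suppose that $\ell$ and $-u$ are confining. Let $\ell^*$ be $\ell$ with its graph translated by a uniform vector in a fixed square. Then*
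$$\mathbb E\,|\Gamma_{\mathcal M}(\ell^*,u)-\Gamma_{\mathcal L}(\ell^*,u)|\le C\tau^{4/3-C\epsilon},$$
*where the constant in the exponent is absolute.*

*Proof.* Up to tiny errors we may make three restrictions. The constraints matter only for $|x|\le\tau^{-\epsilon}$. We have $|h_0(0)|\le\tau^{-2\epsilon}$. Finally, $|h_\tau-h_0|$ and the oscillation of $h_0$ over distance $20\Delta$ are at most $\eta/10$ in this range.

**Step 1: A spliced path.** Let $z_i=i\Delta$. Let $u_i$ be the infimum of $u$, and $\ell_i$ the supremum of $\ell^*$, within distance $5\Delta$ of $z_i$. Move from left to right, observing $y_i=h_{t_i}(z_i)$. Start with $t_i=0$, and set $t_{i+1}=\tau$ if $y_i\ge u_i-\eta$, and $t_{i+1}=0$ otherwise. When $t_i=t_{i+1}$, also observe $h_{t_i}$ on $[z_i,z_{i+1}]$.

By locality, the observations start afresh whenever $t_i=0$. Lemma 7.1 describes a run with $t_i=\tau$, for each of the polynomially many choices of its endpoints. So the law of all the observations is the same for the two evolutions, up to a tiny error.

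Accept the observations if $h_\tau\le u$ on the observed cells of time $\tau$, $h_0\ge\ell^*$ on the observed cells of time $0$, and $\ell_i-\eta\le y_i\le u_i+\eta$ for all $i$. The event defining $\Gamma$ implies acceptance.

Conversely, suppose we accept. A violation of $h_\tau\le u$ on $[z_i,z_{i+1}]$ would force $t_i=t_{i+1}=\tau$, so there is none. A violation of $h_0\ge\ell^*$ on this cell forces $t_i=\tau$ or $t_{i+1}=\tau$. In that case we have a **bottleneck** at $i$: we have $\ell^*-3\eta\le h_0\le u+3\eta$ everywhere, and $h_0$ comes within $3\eta$ of both $\ell^*$ and $u$ within distance $10\Delta$ of $z_i$. It remains to bound the $\mathsf m$-measure of bottlenecks.

**Step 2: Bottlenecks.** Redefine $u_i,\ell_i$ using distance $10\Delta$, and let
$$U_i=\{h_0-h_0(z_i)\le u-u_i+7\eta\},\qquad U_i'=\{h_0-h_0(z_i)\ge\ell^*-\ell_i-7\eta\}.$$
A bottleneck at $i$ implies $U_i\cap U'_i$, $|h_0(z_i)-u_i|\le4\eta$ and $|u_i-\ell_i|\le8\eta$. The process $h_0-h_0(z_i)$ is positively associated, $U_i$ is decreasing, and $U_i'$ is increasing. So bottlenecks have measure at most
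$$8\eta\sum_i\mathbf 1(|u_i-\ell_i|\le8\eta)\,\mathbb P(U_i)\,\mathbb P(U'_i).\tag{7.2}$$

Add to $h_0$ a tent function of height $20\eta$ and half-width $\eta^2$ at $z_i$. Its Cameron–Martin norm is bounded. On $U_i$, the addition moves all maximizers of $h_0-u$ to within $\eta^2$ of $z_i$. By Hölder's inequality, up to a tiny error,
$$\mathbb P(U_i)\le C\,\mathbb P\big(|\operatorname{argmax}(h_0-u)-z_i|\le\eta^2\big)^{1-\epsilon}.$$
Hence $\sum_i\mathbb P(U_i)\le C\tau^{-C\epsilon}$, and the same holds for $U_i'$.

Averaging over the vertical translation of $\ell^*$ replaces the indicator in (7.2) by $C\eta$. Averaging over the horizontal translation replaces $\mathbb P(U_i')$ by $C\Delta\tau^{-C\epsilon}$. The result is at most $C\eta^2\Delta\tau^{-C\epsilon}\le C\tau^{4/3-C\epsilon}$. ∎

### 7.3 Proofs of the main theorems

*Proof of Theorem 1.3.* Fix a dyadic $t>0$. Let $\ell$ and $u$ be finite on nonempty finite sets, and equal to $-\infty$ and $+\infty$ respectively elsewhere. For $s\in[0,t]\cap\tau\mathbb Z$, evolve $h_0\sim\mathsf m$ by $\mathcal L_\sigma$ up to time $s$, and by an independent $\mathcal M$ afterwards. Let $\Gamma_s$ be the measure of $\{h_0\ge\ell^*,\ h_t\le u\}$, averaged over the translation in $\ell^*$.

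The condition $h_t\le u$ is equivalent to $h_{s+\tau}\le\tilde u$, where
$$\tilde u(x)=\min_y[u(y)-\mathcal M(x,s+\tau;y,t)].$$
By (7.1), the conditional probability of $h_0\ge\ell^*$ given $h_s$ equals the probability of $h_s\ge\tilde\ell^*$. Here $\tilde\ell$ is $\ell$ evolved for time $s$ by an independent copy of $\mathcal L_\sigma$. Therefore
$$\Gamma_s-\Gamma_{s+\tau}=\mathbb E\big[\Gamma_{\mathcal M}(\tilde\ell^*,\tilde u)-\Gamma_{\mathcal L}(\tilde\ell^*,\tilde u)\big].$$
By (A4), the functions $\tilde\ell$ and $-\tilde u$ are confining, apart from an event that makes a tiny contribution. Lemma 7.2 gives $|\Gamma_0-\Gamma_t|\le Ct\,\tau^{1/3-C\epsilon}$, which tends to zero for small $\epsilon$.

Now shrink the square of translations. We find that $\{h_0\ge\ell,\ h_t\le u\}$ has the same measure under $\mathcal M$ and $\mathcal L_\sigma$. These events determine the joint law of $(h_0,h_t)$. So the two transition kernels agree for $\mathsf m$-almost every $h_0$.

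Both kernels are continuous under locally uniform convergence of $h_0$ with a common linear upper bound. Since Brownian motion has full support, they agree for all continuous $h_0$ that are bounded above. By decreasing approximation they agree for finitely supported $h_0$. Continuity in $t$ removes the restriction to dyadic times. The theorem of [DZ], after rescaling, gives $\mathcal M\overset d=\mathcal L_\sigma$. ∎

*Proof of Theorems 1.1 and 1.2.* By Proposition 2.3 and Theorem 1.3, every subsequential limit of $\mathcal M_n$ has the form $a^2\mathcal L(x/a,s;y/a,t)$. Moments converge by Theorem 2.1, so the choice of $Q_n$ forces $a=1$. Hence $\mathcal M_n\to\mathcal L$.

Convergence of the variance of $\mathcal M_n(0,0;0,t)$ gives $Q_{tn}/Q_n\to t^{1/3}$ for every $t>0$. Finally, limits of rescaled geodesics are $\mathcal L$-geodesics by Proposition 2.3, and the $\mathcal L$-geodesic between two fixed points is almost surely unique [DOV]. ∎
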